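\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\Mb}{\overline M}
\newcommand{\y}{\mathfrak y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Whittaker's problem and the transcendence of uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve of genus $g\geq 2$ can be given by an equation or by a uniformizing group. We prove that along no arc in moduli space is the equation an algebraic function of the group. This follows from an inequality of Ax--Schanuel type, valid for arbitrary bounded holomorphic functions on Teichm\"uller space.

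Over $\C$, only countably many compact Riemann surfaces are algebraic over the trace field of their Fuchsian group. Over a complete non-archimedean field of residue characteristic $0$, no Mumford curve is algebraic over the trace field of its Schottky group. In particular, every Whittaker curve over such a field has a branch point that is transcendental over the fixed points.

A given algebraic formula for the curve in terms of short elements of the group can be correct in only finitely many residue characteristics. For Mumford curves over number fields we obtain a height inequality that holds at every finite place.
\end{abstract}
\maketitle

\section{\rm Introduction and Summary}

Whittaker \cite{Wh} asked for curves of which both the equation and the Fuchsian group can be written down. See \cite{GG,Si} for the history and for examples, and \cite{FR} for numerical work with Schottky groups. Over a non-archimedean field the question concerns Mumford curves. In the hyperelliptic case, van der Put and Top \cite{PT} study the map $FB$ from the fixed points of a Whittaker group to the branch points of its curve. They show that it is a Galois covering, given by infinite products. These products are used in \cite{KMMP} to compute $p$-adic periods and heights.

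Can such a transcendental recipe be replaced by an algebraic one, at least on some special locus? In genus one the recipe is $q\mapsto j(q)$, and its transcendence is the subject of theorems of Mahler \cite{Ma}, Voloch \cite{Vo} and Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. In higher genus, the theorems of \cite{CLL,CFN,BCFN} keep the group fixed and let a point of the curve move. The Ax--Schanuel theorem of \cite{MPT} lets the curve move, but concerns its period matrix and not its group. All these results use an algebraic group acting on the uniformizing coordinates, and Teichm\"uller space has no such symmetry. Here we treat the functional question for the group itself, in every genus. The contents of the sections are as follows.

\smallskip
\textit{Section~\ref{s2}} fixes the notation and lists the classical facts that are used. Write $t(\gamma)=\tr(\gamma)^2/\det(\gamma)$ for $\gamma\in PGL_2$. The \textit{trace field} $k(\Gamma)$ is generated over $k$ by the $t(\gamma)$, $\gamma\in\Gamma$.

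\smallskip
\textit{Section~\ref{s3}} contains the main result (Theorem~\ref{main}).
\begin{quote}
\textit{Let $U$ be a connected, locally closed complex submanifold of Teichm\"uller space. Let $L$ be the field generated on $U$ by finitely many bounded holomorphic functions on Teichm\"uller space and traces of the Schottky group. Then the moduli of the curve have transcendence degree at least $\dim U$ over $L$.}
\end{quote}
The submanifold $U$ is arbitrary and there are no exceptional loci. The proof uses boundary values of holomorphic discs. The idea of applying the theorems of Fatou and Riesz to discs in Teichm\"uller space is due to Shiga \cite{Sh}, see also \cite{IS}, and Lemma~\ref{shiga} is a variant of his argument.

\smallskip
\textit{Section~\ref{s4}} deals with Whittaker's original setting. There is no family of curves with an algebraic equation and an algebraic Fuchsian group. In a compact part of Teichm\"uller space there are only $O(H^\epsilon)$ individual examples of bounded degree and of height at most $H$ (Theorem~\ref{fuchs}).

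\smallskip
In \textit{Section~\ref{s5}} we recall the universal gluing of projective lines, due to Ihara and Nakamura \cite{IN} and Ichikawa \cite{Ic}. It is used in \textit{Section~\ref{s6}} to pass to non-archimedean fields. Theorem~\ref{almost} holds in almost all residue characteristics and implies (Theorem~\ref{zero}):
\begin{quote}
\textit{Let $k$ be a subfield of characteristic $0$ of the valuation ring of $K$. No Mumford curve $\Omega/\Gamma$ over $K$ is defined over the algebraic closure of $k(\Gamma)$.}
\end{quote}
This is false in positive characteristic.

\smallskip
\textit{Section~\ref{s7}} concerns number fields. If a Mumford curve with trivalent graph and one short element of its group are algebraic, then the shortest edge of the graph is small compared with their heights (Theorem~\ref{height}).

\smallskip
We do \textit{not} decide whether a given group over $\overline\Q$ of genus $\geq2$ has a curve defined over $\overline\Q$. For a fixed prime $p$ we also do not exclude all algebraic families over $\C_p$.

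\section{\rm Groups, traces and Teichm\"uller space}\label{s2}

Throughout, $g\geq 2$. Let $M_g\subset\Mb_g$ be the coarse moduli schemes over $\Z$ of smooth and of stable curves. We fix a closed embedding $\Mb_g\subset\PP^N_\Z$ and write $[X]$ for the moduli point of $X$. If $\gamma\in PGL_2$ has multiplier $\kappa$, then $t(\gamma)=\kappa+2+\kappa^{-1}$.

\subsection{\rm Schottky groups and Whittaker groups}
Let $K$ be a complete non-archimedean field with valuation ring $K^o$. We may and will suppose that $K$ is algebraically closed. A Schottky group $\Gamma\subset PGL_2(K)$ of rank $g$ has a space of ordinary points $\Omega$ and a Mumford curve $X=\Omega/\Gamma$, see \cite{Mu,GP}.

The canonical reduction of $\Omega$ is a tree of projective lines on which $\Gamma$ acts freely. The quotient $\Delta_0$ of the dual tree is the graph of the stable reduction of $X$. Its vertices have valency $\geq3$, so there are finitely many possibilities for $\Delta_0$. The conjugacy class of $\gamma\in\Gamma$ corresponds to a cyclically reduced closed path in $\Delta_0$. We call the number of edges of this path the \textit{width} of $\gamma$. A node with local equation $uv=y$ has \textit{size} $|y|$.

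Suppose that the residue characteristic is not $2$. A Whittaker group is a discontinuous free product $\langle s_0\rangle*\dots*\langle s_g\rangle$ of groups of order two. The words of even length form a Schottky group $\Gamma$, and $\Omega/\Gamma$ is hyperelliptic. We normalize the $2g+2$ fixed points of the $s_i$ by placing three of them at $0,1,\infty$, and we do the same for the branch points.

\begin{lemma}\label{fix}
The normalized fixed points are algebraic over $k(\Gamma)$, for any subfield $k\subset K$.
\end{lemma}
\begin{proof}
Let $L\subset K$ be the algebraic closure of $k(\Gamma)$. The preimage of $\Gamma$ in $SL_2(K)$ is irreducible and has its traces in $L$. After a conjugation, therefore, $\Gamma\subset PGL_2(L)$. Each $s_i$ permutes the fixed points of the elements of $\Gamma\setminus\{1\}$, and these form an infinite subset of $\PP^1(L)$. Hence $s_i$ and its fixed points are defined over $L$. Normalizing preserves this.
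\end{proof}

\subsection{\rm Functions on Teichm\"uller space}
Let $\T$ be the Teichm\"uller space of a closed oriented surface $S$ of genus $g$. Write $\ell_\tau(\alpha)$ for the hyperbolic length at $\tau\in\T$ of an essential simple closed curve $\alpha$. We use the following classical facts.

\smallskip\noindent
(T1) $\T$ is biholomorphic to a bounded domain in $\C^{3g-3}$. The mapping class group acts properly discontinuously, with quotient $M_g(\C)$.

\smallskip\noindent
(T2) Suppose that smooth curves converge in $\Mb_g(\C)$ to a curve with $r\geq1$ nodes. Then there is an $\epsilon>0$ such that eventually exactly $r$ simple closed geodesics have length $<\epsilon$, and these $r$ lengths tend to $0$. See \cite{HK}.

\smallskip\noindent
(T3) Let $\T'$ be the Teichm\"uller space of $S$ with the opposite orientation. A pair $(\tau,\tau')\in\T\times\T'$ determines a quasi-Fuchsian representation of $\pi_1(S)$, holomorphic in the pair \cite{Be1}. For $\tau'=\bar\tau$, the mirror image, it is the Fuchsian representation of $\tau$. Every $\gamma\neq1$ is loxodromic, so its multiplier is a holomorphic function with $0<|\kappa_\gamma|<1$. Bers' inequality \cite{Be2} states that $|\log\kappa_\alpha(\tau,\tau')|\leq2\ell_\tau(\alpha)$ for a suitable branch of the logarithm.

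\smallskip\noindent
(T4) Fix disjoint simple closed curves that cut $S$ into planar pieces. The quotient of $\pi_1(S)$ by the normal subgroup that they generate is a free group $F_g$. For each $\tau$, the corresponding covering of the surface is the ordinary set of a Schottky representation of $F_g$. This representation is unique up to conjugation and holomorphic in $\tau$, see \cite{He}. Again the multipliers satisfy $0<|\kappa_\gamma|<1$.

\smallskip
From now on $\D$ denotes either $\T$ or $\T\times\T'$. Accordingly $\Mb$ denotes $\Mb_g(\C)$ or its square, and $\pi\colon\D\to\Mb$ is the moduli map. A holomorphic function on $\D$ is called \textit{admissible} if it is bounded, or has the form $\kappa+2+\kappa^{-1}$ with $\kappa$ bounded, holomorphic and without zeros. The traces $t(\gamma)$ in (T3) and (T4) are admissible.

\section{\rm The transcendence inequality}\label{s3}

Let $\DD$ be the unit disc. A bounded holomorphic function on $\DD$ has a radial limit at almost every point of $\partial\DD$ (Fatou). Unless the function is identically zero, almost all these limits are non-zero (F. and M. Riesz).

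\begin{lemma}\label{shiga}
Let $h\colon\DD\to\D$ be holomorphic. For almost every $\zeta\in\partial\DD$ the following holds. If $\pi(h(r\zeta))$ converges in $\Mb$ as $r\to1$, then $h(r\zeta)$ converges in $\D$.
\end{lemma}
\begin{proof}
It suffices to treat $\D=\T$. Suppose that $\pi(h(r\zeta))\to x$.

Assume first that $x\in M_g(\C)$. By (T1), the preimage of a small neighbourhood of $x$ is a disjoint union of relatively compact open sets. The closure of each contains exactly one point above $x$. The path $h(r\zeta)$ eventually stays in one of these sets, and so it converges.

Assume now that $x$ is a singular curve. By (T2), for $r$ close to $1$ there is a simple closed geodesic of length $<\epsilon/2$ and none with length in $[\epsilon/2,\epsilon)$. Lengths are continuous in $r$, so one fixed curve $\alpha$ satisfies $\ell_{h(r\zeta)}(\alpha)\to0$. Fix $\tau'\in\T'$ and put $u_\alpha(z)=1-\kappa_\alpha(h(z),\tau')$. This is a bounded holomorphic function without zeros. By Bers' inequality it has radial limit $0$ at $\zeta$. For each $\alpha$ such $\zeta$ form a null set, and there are countably many $\alpha$.
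\end{proof}

\begin{proposition}\label{count}
Let $f\colon\D\to\C^n$ have admissible components. Let $Z\subset\C^n\times\Mb$ be a constructible set with finite fibres over $\C^n$. Then
\[\Sigma_Z=\{\tau\in\D\mid (f(\tau),\pi(\tau))\in Z\}\]
is countable.
\end{proposition}
\begin{proof}
Pulling $Z$ back along the maps $\kappa\mapsto\kappa+2+\kappa^{-1}$, we may suppose that $f$ is bounded. We may also suppose that $Z=Z_1\setminus Z_2$ with $Z_1,Z_2$ Zariski closed. We show that every point of $\Sigma_Z$ is isolated.

\smallskip\noindent\textit{First step: a closed curve.}
Suppose that $\tau\in\Sigma_Z$ is not isolated. Then the closed analytic subset $\Sigma_{Z_1}$ of $\D$ has positive dimension at $\tau$. In the coordinates of (T1), cut it with general hyperplanes through $\tau$ until the local dimension is $1$, and take an irreducible component through $\tau$. This gives an irreducible analytic curve $C$, \textit{closed in $\D$}, with $\tau\in C\subset\Sigma_{Z_1}$.

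The normalization $\widetilde C$ carries a non-constant bounded holomorphic function. Hence its universal covering is $\DD$. Let $h\colon\DD\to\widetilde C\to\D$ be the composite map.

\smallskip\noindent\textit{Second step: the moduli have boundary values.}
Let $Y$ be the Zariski closure of $(f,\pi)(C)$ and let $V\subset\C^n$ be its projection. Since $\Mb$ is complete, $V$ is the Zariski closure of $f(C)$. The variety $Y$ is irreducible and $Y\cap Z$ is a non-empty open subset of it. Hence $\dim Y=\dim V$. So there is a polynomial $P$, not identically zero on $V$, such that the fibre $Y_v$ is finite whenever $P(v)\neq0$.

The function $P\circ f\circ h$ is bounded and not identically zero. Therefore, for almost every $\zeta$, the point $f(h(r\zeta))$ tends to some $v\in V$ with $P(v)\neq0$. The cluster set of the path $\pi(h(r\zeta))$ in the compact space $\Mb$ is connected. It lies in the finite set $Y_v$, because $Y$ is closed. Thus $\pi(h(r\zeta))$ converges.

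\smallskip\noindent\textit{Third step: the contradiction.}
By Lemma~\ref{shiga} there is a $\zeta$ such that $h(r\zeta)$ converges in $\D$. The limit lies on $C$, since $C$ is closed. The map $\widetilde C\to C$ is proper with finite fibres, so the image of the radius converges in $\widetilde C$ as well. A lift of a convergent path to a covering space converges. Hence $r\zeta$ converges in $\DD$ as $r\to1$, which is absurd.
\end{proof}

\begin{theorem}\label{main}
Let $f\colon\D\to\C^n$ have admissible components, and let $U\subset\D$ be a connected, locally closed complex submanifold. Let $Z\subset\C^n\times\Mb$ and $V\subset\C^n$ be the Zariski closures of $(f,\pi)(U)$ and of $f(U)$. Then
\[\dim Z\ \geq\ \dim V+\dim U.\]
\end{theorem}
\begin{proof}
Both $Z$ and $V$ are irreducible. Put $e=\dim Z-\dim V$ and choose a transcendence basis $\phi=(\phi_1,\dots,\phi_e)$ of $\C(Z)$ over $\C(V)$. On some dense open $Z^0\subset Z$, the $\phi_i$ are regular and the map $Z^0\to V\times\C^e$ has finite fibres.

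The preimage $U^0\subset U$ of $Z^0$ is open and not empty. Choose a value $c$ of $\phi$ on $U^0$. The fibre of $U^0$ over $c$ has dimension at least $\dim U-e$. It is countable, by Proposition~\ref{count} applied to $Z^0\cap\{\phi=c\}$. Hence $\dim U\leq e$.
\end{proof}

\begin{remarks}
(1). Suppose that the Zariski closure $W$ of $\pi(U)$ has the same dimension as $U$. Then the theorem gives $Z=V\times W$, and equality holds. So on an algebraic family of curves, every algebraic relation between traces and moduli follows from relations among the traces alone and among the moduli alone.

(2). The Cayley transform of the period matrix is bounded. Thus $f$ may contain at the same time the period matrix, the Bers coordinates and the traces of several Schottky uniformizations. For the period matrix alone, the inequality is a consequence of \cite{MPT}.
\end{remarks}

\section{\rm Explicit uniformization over $\C$}\label{s4}

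Choose $\gamma_1,\dots,\gamma_n\in\pi_1(S)$ whose Fuchsian traces $t=(t(\gamma_1),\dots,t(\gamma_n))$ determine the point of $\T$ (Fricke).

\begin{theorem}\label{fuchs}
{\rm(1)} Only countably many compact Riemann surfaces of genus $g$ are defined over the algebraic closure of $\Q(\Gamma)$, where $\Gamma$ is their Fuchsian group. The same holds when $\Gamma$ is one of their Schottky groups.

{\rm(2)} An algebraic curve $C\subset\C^n\times M_g(\C)$ contains $(t(\tau),\pi(\tau))$ for only countably many $\tau\in\T$.

{\rm(3)} Let $E\subset\T$ be compact, $d\geq1$ and $\epsilon>0$. The number of $\tau\in E$ for which $t(\tau)$ and $\pi(\tau)$ are algebraic, of degree $\leq d$ and of multiplicative height $\leq H$, is $O(H^\epsilon)$.
\end{theorem}
\begin{proof}
(1). In the Fuchsian case $\Q(\Gamma)$ is real, so its algebraic closure is stable under complex conjugation. If $[X]$ is algebraic over $\Q(\Gamma)$, then so is $[\overline X]$. Both are then algebraic over the field generated by finitely many traces. The corresponding polynomial equations, together with the non-vanishing of their leading coefficients, define a constructible set $Z$ over $\Q$ with finite fibres. We have $(\tau,\bar\tau)\in\Sigma_Z\subset\T\times\T'$. There are countably many choices for the traces and for $Z$, and Proposition~\ref{count} applies to each. For Schottky groups, use (T4) and $\D=\T$.

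(2). We may suppose that $C$ is irreducible. If $t$ is constant on $C$, then there is at most one $\tau$. Otherwise let $C'$ be the complex conjugate curve, and apply Proposition~\ref{count} to $\{(t,x,x')\mid(t,x)\in C,\ (t,x')\in C'\}$.

(3). We may suppose that $E$ is a closed ball whose image lies in a standard affine chart of $\PP^N$, with coordinates $x$. The image of $E$ under the real analytic map $(t,\operatorname{Re}x,\operatorname{Im}x)$ is compact and subanalytic. By (2) it contains no semi-algebraic arc. A set with these properties has $O(H^\epsilon)$ algebraic points of bounded degree and height $\leq H$, by Pila's extension \cite{Pi} of the Pila--Wilkie theorem. Taking real and imaginary parts keeps the degree bounded and increases the height at most polynomially.
\end{proof}

\section{\rm Gluing projective lines}\label{s5}

This section describes the construction of \cite{IN,Ic} in coordinates suited to our purpose.

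Let $\Delta$ be obtained from one of the graphs $\Delta_0$ by bisecting every edge, so that $\Delta$ has no loops. Take a variable $a_h$ for each oriented edge $h$ and a variable $y_e$ for each edge $e=\{h,\bar h\}$. Put
\[A=\Z\big[a_h,\ (a_h-a_{h'})^{-1}\big],\qquad \y=(y_e)_e\subset A[[y]],\qquad Y=\prod_ey_e,\]
where $h\neq h'$ run over the oriented edges with a common origin. For each vertex $v$ take a projective line with coordinate $z_v$. If $h$ goes from $v$ to $v'$, the gluing rule is
\begin{equation}\label{glue}
(z_v-a_h)(z_{v'}-a_{\bar h})=y_e .
\end{equation}
Equivalently $z_v=\phi_h(z_{v'})$, where
\[\phi_h=\begin{pmatrix}a_h&y_e-a_ha_{\bar h}\\1&-a_{\bar h}\end{pmatrix},\qquad\det\phi_h=-y_e.\]
For a closed path $c=h_1\cdots h_l$ put $t_c=t(\phi_{h_1}\cdots\phi_{h_l})\in A[y][Y^{-1}]$. Suppose that $c$ is cyclically reduced and not trivial. Then the trace of the product is congruent modulo $\y$ to the unit $\prod_i(a_{h_{i+1}}-a_{\bar h_i})$, while the determinant is a non-constant monomial in $y$.

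Over $A[y]/\y^j$, the lines $\PP^1\setminus\{a_h\}_h$ and the neighbourhoods \eqref{glue} of the nodes glue to a proper flat nodal curve. These curves are compatible as $j$ varies, and the sections $z_v=\infty$ form a relatively ample divisor. Grothendieck's existence theorem yields a nodal curve over $A[[y]]$. Its stabilization defines a morphism
\[\mu=(\mu_0:\dots:\mu_N)\colon\Spec A[[y]]\to\Mb_g.\]
Here the $\mu_i\in A[[y]]$ generate the unit ideal; such coordinates exist because $A$, and hence $A[[y]]$, has trivial Picard group.

\begin{lemma}\label{chart}
{\rm(1)} Let $\Gamma\subset PGL_2(K)$ be a Schottky group with graph $\Delta_0$. There is a continuous homomorphism $A[[y]]\to K^o$, with $0<|y_e|<1$, that sends $\mu$ to $[\Omega/\Gamma]$ and each $t_c$ to the corresponding $t(\gamma)$. Each node has size $|y_e|^2$, where $e$ is either half of its edge.

{\rm(2)} Let $a^0\in(\Spec A)(\C)$. Near $(a^0,0)$ there is a holomorphic family of nodal curves whose moduli map has Taylor expansion $\mu$. Where $Y\neq0$, its members are smooth and are uniformized by Schottky groups with traces $t_c$.
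\end{lemma}
\begin{proof}
(1). Refine the reduction of $\Omega$ by inserting a line at the middle of each node. For each line choose a coordinate $z$ on $\PP^1_K$ that reduces to a coordinate on that line, with pole not reducing to a node. Since $\Gamma$ acts freely, this can be done equivariantly.

Let $z,z'$ belong to the origin and the end of a lift of $h$. Define $a_h$ as the value of $z$ at the pole of $z'$. It lies in $K^o$ and reduces to the node $h$, so the differences $a_h-a_{h'}$ are units. The function $(z-a_h)(z'-a_{\bar h})$ has divisor $0$. It is therefore a constant $y_e$, and $|y_e|$ is the size of the node of the refined reduction.

The specialized formal curve is glued from the same charts as the pure affinoid covering of $\Omega/\Gamma$. So its generic fibre is $\Omega/\Gamma$. In the coordinate at the base vertex, the element $\gamma$ belonging to $c$ is $\phi_{h_1}\cdots\phi_{h_l}$.

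(2). Perform the gluing \eqref{glue} analytically, in fixed small discs around the $a_h$. On every infinitesimal neighbourhood of $(a^0,0)$ this gives the analytification of the algebraic family. That proves the first assertion.

For $Y\neq0$, the map $\phi_h$ sends the exterior of the circle $|z_{v'}-a_{\bar h}|=|y_e|^{1/2}$ onto the interior of the circle $|z_v-a_h|=|y_e|^{1/2}$. Gluing first along a maximal subtree of $\Delta$ gives a sphere with $2g$ disjoint round holes. The remaining $g$ edges pair these holes by M\"obius transformations. These generate the required Schottky group.
\end{proof}

\section{\rm Mumford curves and Whittaker curves}\label{s6}

\subsection{\rm Almost all residue characteristics}
In the next theorem, $Z$ plays the role of a possibly many-valued algebraic formula for the curve in terms of $n$ traces. The field $K$ may have any characteristic.

\begin{theorem}\label{almost}
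Let $B\subset\C$ be a finitely generated ring. Let $Z\subset\Af^n_B\times M_{g,B}$ be a constructible set such that $Z(\C)\to\C^n$ has finite fibres. For every $w$ there is a non-zero $b\in B$ with the following property.

Let $B[1/b]\to K^o$ be any homomorphism, let $\Gamma\subset PGL_2(K)$ be a Schottky group of rank $g$, and let $\gamma_1,\dots,\gamma_n\in\Gamma$ have width $\leq w$. Then
\[\big(t(\gamma_1),\dots,t(\gamma_n),[\Omega/\Gamma]\big)\notin Z(K).\]
\end{theorem}
\begin{proof}
There are finitely many possibilities for $\Delta$ and for the paths $c_1,\dots,c_n$ of the $\gamma_i$. We fix one and write $t=(t_{c_1},\dots,t_{c_n})$. We may also suppose that $Z$ is given in $\Af^n\times\PP^N$ by $F_1=\dots=F_r=0$ and $G\neq0$. For $m$ large, the elements
\[f_i=Y^mF_i(t,\mu),\qquad \psi=Y^{m+1}G(t,\mu)\]
lie in $R_B=(A\otimes B)[[y]]$, and $Y$ divides $\psi$. Put $I=(f_1,\dots,f_r)\subset R_B$ and $R=(A\otimes\C)[[y]]$.

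\smallskip\noindent\textit{First step: $\psi$ is nilpotent in $R/IR$.}
The ring $R$ is noetherian. Its maximal ideals correspond to the points $(a^0,0)$, and the completions are $\C[[a-a^0,y]]$. By Lemma~\ref{chart}(2), the $f_i$ and $\psi$ are convergent series at such a point, up to formal units.

Suppose that $\psi$ does not vanish on the analytic germ $\{f_1=\dots=f_r=0\}$. Then this germ contains a holomorphic disc, centred at $(a^0,0)$, on which $\psi$ vanishes only at the centre. The curve is singular at the centre and smooth elsewhere, so its moduli point is not constant. A small disc away from the centre lifts to a non-constant holomorphic map into $\T$. Its image lies in $\Sigma_{Z(\C)}$, formed with the Schottky traces of (T4). This contradicts Proposition~\ref{count}.

By the analytic Nullstellensatz, a power of $\psi$ lies in the ideal generated by $I$ in the completion. By faithful flatness the same holds in the localization of $R$. As this is true at every maximal ideal, $\psi^\nu\in IR$ for some $\nu$.

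\smallskip\noindent\textit{Second step: a single denominator.}
Put $Q_j=R_B/(I+\y^j)$. The graded ring $\bigoplus_j(I+\y^j)/(I+\y^{j+1})$ is a quotient of $(A\otimes B)[y]$, hence of finite type over $B$. By generic flatness it becomes flat after inverting one element $b\neq0$ of $B$. Then every $Q_j[1/b]$ is flat over $B[1/b]$, being a successive extension of graded pieces. So it embeds in $Q_j\otimes_B\C=R/(IR+\y^jR)$. We conclude that $\psi^\nu=0$ in $Q_j[1/b]$ for \textit{all} $j$.

\smallskip\noindent\textit{Third step: specialization.}
Suppose that $\Gamma$ violates the theorem for this $b$. Lemma~\ref{chart}(1) gives a homomorphism $R_B\to K^o$ that kills $I$, does not kill $\psi$, and sends $b$ to a unit. By the second step $|\psi|^\nu\leq(\max_e|y_e|)^j$ for all $j$. Thus $\psi$ maps to $0$, a contradiction.
\end{proof}

\subsection{\rm Residue characteristic zero}
In this subsection $k\subset K^o$ is a field of characteristic $0$. An example is $k=\C$, with $K$ containing $\C((T))$.

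\begin{theorem}\label{zero}
For every Schottky group $\Gamma\subset PGL_2(K)$ of rank $g$, the point $[\Omega/\Gamma]$ is transcendental over $k(\Gamma)$.
\end{theorem}
\begin{proof}
Suppose not. Let $x_1,\dots,x_N$ be the coordinates of $[\Omega/\Gamma]$ in a standard affine chart. There are finitely many traces $t=(t(\gamma_1),\dots,t(\gamma_n))$ and polynomials $\Phi_i$ over $k$ such that $\Phi_i(t,x_i)=0$, where the leading coefficient of $\Phi_i$ in $x_i$ does not vanish at $t$.

The coefficients of the $\Phi_i$ generate a ring $B\subset k$, which we embed in $\C$. The equations and the conditions on the leading coefficients define a set $Z$ as in Theorem~\ref{almost}. Take for $w$ the largest width of the $\gamma_i$. Since $B[1/b]\subset k\subset K^o$ for every $b\neq0$, that theorem gives a contradiction.
\end{proof}

\begin{corollary}\label{indep}
Suppose that $\Omega/\Gamma$ is defined over a field $F$ with $k\subset F\subset K$ and $\trdeg(F/k)=1$. Let $u_1,\dots,u_r\in K$ be algebraic over $k(\Gamma)$ and algebraically independent over $k$. Then they are algebraically independent over $F$. In particular, the multiplier of every $\gamma\neq1$ is transcendental over $F$.
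\end{corollary}
\begin{proof}
Choose $x\in F$ transcendental over $k$, so that $F$ is algebraic over $k(x)$. By Theorem~\ref{zero}, $x$ is transcendental over $k(\Gamma)$, hence over $k(u_1,\dots,u_r)$. So $x,u_1,\dots,u_r$ are algebraically independent over $k$. A multiplier satisfies $0<|\kappa|<1$ and is therefore transcendental over $k$.
\end{proof}

\begin{corollary}
For every Whittaker group over $K$, some normalized branch point is transcendental over the field generated over $k$ by all the normalized fixed points.

If the normalized branch points lie in a field $F$ of transcendence degree $1$ over $k$, then each finite normalized fixed point is either algebraic over $k$ or transcendental over $F$.
\end{corollary}
\begin{proof}
The moduli point is rational over the field generated by the branch points. Now combine Lemma~\ref{fix} with Theorem~\ref{zero} and Corollary~\ref{indep}.
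\end{proof}

\begin{remarks}
(1). Theorem~\ref{zero} fails in characteristic $p$. Take a quaternion division algebra over $\mathbb F_q(T)$ that splits at $\infty$, and a torsion-free congruence subgroup $\Gamma$ of the projective unit group of a maximal order. The traces of $\Gamma$ and the modular curve $\Omega/\Gamma$ are both algebraic over $\mathbb F_q(T)$. See \cite{Pa} for hyperelliptic curves of this kind.

(2). The element $b$ in Theorem~\ref{almost} cannot be omitted in characteristic $0$ either. By \v Cerednik's theorem \cite{Ce}, suitable Shimura curves are Mumford curves at a prime $p$, with a group that has algebraic traces. If $B=\Z$ and $Z$ is the closure of the corresponding algebraic point, then $p$ divides $b$ once $w$ is large enough.
\end{remarks}

\section{\rm Mumford curves over number fields}\label{s7}

Here Theorem~\ref{main} is combined with an auxiliary polynomial, in the spirit of Bombieri's method for $G$-functions \cite{Bo}. Because that theorem has no exceptional loci, the resulting inequality has none.

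Let $h$ denote the absolute logarithmic height. Let $v$ be a finite place of a number field $F$, and let $K$ be the completed algebraic closure of $F_v$. For $x\in K^*$ put $\lambda(x)=-\log\|x\|_v$, where $\|\ \|_v$ is normalized as in the definition of $h$. For a Mumford curve $X$ over $K$, let $\ell_v(X)$ be the minimum of $\lambda(y)$ over the nodes $u_1u_2=y$ of its stable model.

\begin{theorem}\label{height}
For all $g$, $w$ and $\epsilon>0$ there is a constant $C$, independent of $F$ and $v$, with the following property. Let $X=\Omega/\Gamma$ be a Mumford curve of genus $g$ over $K$ with trivalent graph, and let $\gamma\in\Gamma\setminus\{1\}$ have width $\leq w$. If $[X]$ and $t(\gamma)$ are rational over $F$, then
\[\ell_v(X)\leq\epsilon\,\big(h([X])+h(t(\gamma))\big)+C.\]
\end{theorem}
\begin{proof}
Fix the graph $\Delta_0$ and the path $c$ of $\gamma$. Put $\eta=h([X])+h(t(\gamma))$. Let $Z\subset\Af^1\times\Mb_g$ be an irreducible closed subvariety over $\Q$, of dimension $d$, with integral equations $F_i$. By noetherian induction it suffices to prove the inequality, with $C$ depending on $Z$, for the points $(t(\gamma),[X])$ of $Z$ outside a proper closed subset.

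\smallskip\noindent\textit{First step: a dimension bound.}
Since $\Delta_0$ is trivalent, there is one complex stable curve with rational components and graph $\Delta_0$. Let $(\mathcal O,\mathfrak m)$ be the analytic local ring of its universal deformation. The smoothing parameters of the $3g-3$ nodes are coordinates. Let $s$ be their product, and write $\mu$ also for the moduli map on this germ.

Where $s\neq0$, the vanishing cycles define a Schottky uniformization. The multiplier of $c$ is single-valued, since twists along these cycles act trivially on the conjugacy classes of the free group. It is bounded and has no zeros, so it extends to a unit times a monomial. Thus $s^{m_0}t\in\mathcal O$ for some $m_0$ depending only on $c$, where $t$ is the trace of $c$.

The stabilization of the family of Lemma~\ref{chart}(2) is induced from this deformation. Each smoothing parameter pulls back to a unit times $y_ey_{e'}$, where $e,e'$ are the two halves of the edge. The description of $t_c$ in Section~\ref{s5} now shows that the multiplier vanishes at the origin. So $t\to\infty$ there.

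Let $\mathfrak a\subset\mathcal O$ be generated by the $s^mF_i(t,\mu)$, for one large $m$. Let $I\subset A[[y]]$ be generated by the $Y^mF_i(t_c,\mu)$. Put $\mathfrak b=(\mathfrak a:s^\infty)$ and choose $\nu$ with $s^\nu\mathfrak b\subset\mathfrak a$.

An irreducible component of the zero set of $\mathfrak b$ passes through the origin and is not contained in $s=0$. So $t$ is not constant on it. Apply Theorem~\ref{main} to a small smooth piece of this component, lifted to $\T$. It shows that the component has dimension at most $d-1$. Hence $\dim_\C\mathcal O/(\mathfrak b+\mathfrak m^M)=O(M^{d-1})$. For $d\leq1$ there are no components and this space is zero.

\smallskip\noindent\textit{Second step: the auxiliary polynomial.}
Consider polynomials $P$ of degree $\leq D$ in $t$ that are homogeneous of degree $D$ on $\PP^N$. Modulo those vanishing on $Z$, they form a space of dimension at least a positive constant times $D^d$. Fix a positive integer $\Lambda$ and put $M=\Lambda D$. For some large $D\geq\nu$ there is therefore a complex $P$, not vanishing identically on $Z(\C)$, with $s^{m_0D}P(t,\mu)\in\mathfrak b+\mathfrak m^M$.

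Multiply by $s^\nu$ and pull back at each point $(a^0,0)$. Membership of an ideal in $(A\otimes\C)[y]/\y^M$ can be tested in the completed local rings. So $Y^{m_0D+\nu}P(t_c,\mu)$ is zero in $\big(A[[y]]/(I+\y^M)\big)\otimes\C$.

This is a linear condition on $P$, defined over $\Q$. We may thus choose $P$ with integer coefficients and still not vanishing on $Z$. Then there is an integer $b\geq1$ with
\begin{equation}\label{aux}
b\,Y^{m_0D+\nu}P(t_c,\mu)\in I+\y^M\quad\text{in }A[[y]].
\end{equation}

\smallskip\noindent\textit{Third step: Liouville's inequality.}
Let $(t(\gamma),[X])$ be a point of $Z$ at which $P\neq0$, and specialize by Lemma~\ref{chart}(1). Then $I$ maps to $0$, every $\lambda(y_e)$ is at least $\ell_v(X)/2$, and $\max_i|\mu_i|=1$. The product formula gives $\lambda(P(t_c,\mu))\leq D\eta+C_P$.

Choose finitely many integral forms $G_j$ defining the boundary of $\Mb_g$. Each $G_j(\mu)$ vanishes modulo every $y_e$, so it is divisible by $Y$. Some $G_j$ is non-zero at $[X]$. The product formula then gives $\lambda(Y)\leq C_1(\eta+1)$, with $C_1$ depending only on $g$. Now \eqref{aux} yields
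\[\tfrac12\Lambda D\,\ell_v(X)\leq\log b+(m_0+1)DC_1(\eta+1)+D\eta+C_P.\]
It remains to take $\Lambda\geq2((m_0+1)C_1+1)/\epsilon$.
\end{proof}

\noindent\textit{Example.} Let $p$ be odd. Consider the Whittaker groups with fixed points $\{0,p^n\}$, $\{1,1+p^n\}$, $\{\infty,p^{-n}\}$, which have configuration (a) of \cite{PT}. The stable reduction consists of two lines meeting in three nodes of size $|p|^{2n}$. The element $s_1s_0$ has width $2$, and its trace has height $O(n)$. Suppose that the normalized branch points are algebraic of bounded degree for infinitely many $n$. Then, by Theorem~\ref{height}, their largest height divided by $n$ tends to infinity along these $n$.

\end{document}
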